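\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title[The crossover of random band matrices]
{Bosonization at the crossover\\ of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenvalues of an $N\times N$ random band matrix of width $W$ are
expected to pass from Wigner--Dyson to Poisson statistics in the window
$W\asymp\sqrt N$. We determine the limiting pair correlation throughout
this window for the unitary band ensemble built from Haar blocks, and at
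the band centre for a Hermitian band ensemble with Cauchy blocks. The
limit is expressed through two independent Brownian motions, one on the
hyperbolic plane and one on the sphere. It is that of the sine process
exactly when $N/W^2\to0$, and Poissonian exactly when $N/W^2\to\infty$.
The proof rests on a bosonization formula for Haar averages, which gives
an exact solution at every size and turns the band width into an exponent.
\end{abstract}
\maketitle

\section{Introduction and overview}

For more than thirty years, random band matrices have been the simplest
setting in which Poisson and Wigner--Dyson statistics compete. Numerical
work \cite{CMI} and the supersymmetry method \cite{FM} led to the
prediction that the local statistics of an $N\times N$ matrix of band
width $W$ depends only on $N/W^2$. It should be Wigner--Dyson when this
ratio is small, Poisson when it is large, and of a new kind in between.
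Much is now known on both sides of the threshold. For
$W\ge N^{1/2+\epsilon}$, bulk universality was proved by Yau and Yin
\cite{YY} and by Erd\H os and Riabov \cite{ER}, after M.\ and T.\
Shcherbina \cite{SS} had found the two-point function of a block model.
For $W^2\ll N$, Drogin \cite{Dr} proved localization. Han \cite{Han} has
treated the Poisson and Ginibre regimes of non-Hermitian block band
matrices.

Far less is known about eigenvalues inside the window $W\asymp\sqrt N$.
The closest rigorous result known to us is due to T.\ Shcherbina
\cite{Sh}, who found a crossover for the average of a product of two
characteristic polynomials. That average involves only anti-commuting
variables and does not give an eigenvalue correlation function.
Intermediate point processes have been constructed for weakly disordered
scalar operators \cite{KS,KVV}, where the band width does not grow. In
physics, Altland and Fuchs \cite{AF} studied the pair correlation in the
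window by means of the non-linear sigma model \cite{Ef}, without a
controlled derivation from a matrix ensemble.

In this paper we find the limiting pair correlation of two band ensembles
for every value of $\lim N/W^2$ in $[0,\infty]$. To our knowledge this is
the first proof of a crossover law for eigenvalues at $W\asymp\sqrt N$.
It also locates the threshold with no loss of powers or logarithms on
either side. The result has two limitations: we do not prove convergence
of the higher correlation functions, and we do not treat band matrices
with independent Gaussian entries.

Our method is in the spirit of the superbosonization of Littelmann, Sommers and
Zirnbauer \cite{LSZ}. There, an integral with $\mathrm U_n$-symmetry is
rewritten in terms of invariants and transferred to the product of a
non-compact and a compact symmetric space. The new domain does not depend
on $n$, which survives as an exponent. We make a similar reduction for each Haar
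block of a band matrix, with three consequences: (i) the recursion along
the band becomes linear and closes exactly; (ii) its bosonic and fermionic
parts are independent random walks with steps of size $n^{-1/2}$;
(iii) all terms are positive, so that the critical limit follows from an
invariance principle.

The paper is organized as follows. Sects.\ \ref{s:set}--\ref{s:ill} state
the results. Sect.\ \ref{s:mot} reduces the problem to averages over
single blocks, by a factorization of the characteristic polynomial of the
kind familiar for CMV matrices \cite{KS}.

Sect.\ \ref{s:bos} contains the bosonization formula and the exact
solution. For Haar averages, the passage to a dual symmetric space is
Zirnbauer's colour-flavour transformation \cite{Z}. We need only a radial
form of it, which we prove by characters and Euler integrals, following a
method of Fyodorov and Khoruzhenko \cite{FK}.

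Sect.\ \ref{s:sec} separates the two sectors. For the continuous sigma
model of a wire such a decoupling was used by Rejaei \cite{Re}; here it
holds for the matrix ensemble itself. Sect.\ \ref{s:lim} takes the limits.

\subsection{Basic setting}\label{s:set}

Let $N=nL$ and write $\mathbb C^N=H_1\oplus\dots\oplus H_L$ with
$H_j=\mathbb C^n$. Put $H_0=H_{L+1}=0$. For $0\le j\le L$ let $\sigma_j$
be independent Haar-distributed unitary operators on $H_j\oplus H_{j+1}$,
and define
\begin{equation}
 U=\Big(\bigoplus_{j\ \mathrm{even}}\sigma_j\Big)
   \Big(\bigoplus_{j\ \mathrm{odd}}\sigma_j\Big).
\end{equation}
This is a block CMV matrix, or scattering zipper \cite{MS}. Its entries
vanish at distance $3n$ or more from the diagonal. Thus $n$ plays the role
of $W$, and the relevant ratio is $N/n^2=L/n$. The law of $U$ is invariant
under conjugation by $\mathrm U_n\times\dots\times\mathrm U_n$ and under
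$U\mapsto e^{i\theta}U$.

If $e^{i\theta_k}$ are the eigenvalues of $U$, the points
$N(\theta_k+2\pi l)/2\pi$, $l\in\mathbb Z$, form a stationary process
$\mathcal P$ of density one. Its \emph{pair correlation measure} $\rho_N$,
with the diagonal included, is defined by
\begin{equation}\label{e:rho}
 \E\sum_{p,p'\in\mathcal P}\varphi(p,p')
 =\iint\varphi(p,p+\omega)\,dp\,\rho_N(d\omega).
\end{equation}
It is encoded in the function
\begin{equation}\label{e:PhiN}
 \Phi_N(\eta)=\sum_{k\ge1}\frac{1-e^{-\eta k/N}}{k^2}\,\E|\Tr U^k|^2
 \qquad(\operatorname{Re}\eta>0).
\end{equation}
Indeed, $-\Phi_N''$ is the Laplace transform of the spectral form factor,
and Poisson summation gives, for $y>0$ and $\omega\in\mathbb R$,
\begin{equation}\label{e:poi}
 \frac1\pi\int\frac{y\,\rho_N(d\omega')}{(\omega-\omega')^2+y^2}
 =1-2\operatorname{Re}\Phi_N''\big(2\pi(y+i\omega)\big).
\end{equation}

\subsection{Crossover formula}\label{s:for}

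Let $D=[0,\infty)\times[0,1]$, with coordinates $\lambda,\mu$. For
$0\le t<\infty$ let $\lambda_s$ and $\mu_s$ be independent diffusions with
generators
\begin{equation}\label{e:gen}
 t\,\partial_\lambda\,\lambda(1+\lambda)\,\partial_\lambda
 \qquad\text{and}\qquad
 t\,\partial_\mu\,\mu(1-\mu)\,\partial_\mu .
\end{equation}
These are the radial parts of Brownian motion on the hyperbolic plane and
on the sphere, in the coordinates $\sinh^2(r/2)$ and $\sin^2(r/2)$. For
$\eta>0$ put
\[
 v_s(\lambda,\mu)=\mathbb E_{\lambda,\mu}
 \exp\Big(-\eta\int_0^s(\lambda_r+\mu_r)\,dr\Big)
\]
and
\begin{equation}\label{e:Phit}
 \Phi_t(\eta)=\eta\int_0^1\left(
 \int_D\frac{v_s(\lambda,\mu)}{\lambda+\mu}\,d\lambda\,d\mu
 +t(1-s)\,v_s(0,0)\right)ds .
\end{equation}
For $t=\infty$ put $\Phi_\infty(\eta)=-\eta\log\eta$.

\begin{thm}\label{t:main}
Let $n,L\to\infty$ with $L/n\to t\in[0,\infty]$. Then $\Phi_t''$ extends
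analytically to $\operatorname{Re}\eta>0$, and $\Phi_N''\to\Phi_t''$
locally uniformly there. The measures $\rho_N$ converge vaguely to
\begin{equation}\label{e:rhot}
 \rho_t(d\omega)=\lim_{y\downarrow0}
 \Big(1-2\operatorname{Re}\Phi_t''\big(2\pi(y+i\omega)\big)\Big)d\omega .
\end{equation}
The map $t\mapsto\rho_t$ is continuous and injective on $[0,\infty]$, and
\[
 \rho_0=\delta_0+\Big(1-\frac{\sin^2\pi\omega}{\pi^2\omega^2}\Big)d\omega,
 \qquad \rho_\infty=\delta_0+d\omega .
\]
For $0<t<\infty$ one has $\Phi_t(\eta)\sim\sqrt{t\eta}$ as $\eta\to\infty$.
\end{thm}

The square root in the last statement is the behaviour predicted for
diffusive wires by Altshuler and Shklovskii \cite{AS}.

\subsection{Illustration}\label{s:ill}

The same law governs a Hermitian band matrix. Replace each $H_j$ by two
copies $H_j^-\oplus H_j^+$, and let $J$ be the operator that exchanges the
two copies for every $j$. Let $h_0,\dots,h_L$ be independent Hermitian
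matrices, where $h_j$ acts on $H_j^+\oplus H_{j+1}^-$ and has density
proportional to $\det(1+h_j^2)^{-m}$, with $m$ its size. This is the
Cauchy, or Lorentzian, ensemble \cite{Br}. The matrix
\[
 \mathcal H=J+h_0\oplus\dots\oplus h_L
\]
has size $2N$ and is block tridiagonal, with diagonal blocks of size at
most $2n$. It is an orbital model with invariant, non-Gaussian disorder
and deterministic hopping.

\begin{cor}\label{c:herm}
Let $E_k$ be the eigenvalues of $\mathcal H$. If $n,L\to\infty$ and
$L/n\to t\in[0,\infty]$, then for all $\varphi\in C_c(\mathbb R^2)$
\[
 \E\sum_{k,l}\varphi\Big(\frac{NE_k}\pi,\frac{NE_l}\pi\Big)
 \longrightarrow\iint\varphi(p,p+\omega)\,dp\,\rho_t(d\omega).
\]
\end{cor}

\section{Motivation: scattering along the chain}\label{s:mot}

Let $\Sigma=\sigma_0\oplus\dots\oplus\sigma_L$ act on the doubled space of
Sect.\ \ref{s:ill}, with $\sigma_j$ acting on $H_j^+\oplus H_{j+1}^-$. The
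even blocks act on one copy of $\mathbb C^N$, the odd blocks act on
another, and $J$ exchanges the two. Hence
\begin{equation}\label{e:double}
 \det(1-zJ\Sigma)=\det(1-z^2U).
\end{equation}

For $\sigma\in\mathrm U_{2n}$, written in $n\times n$ blocks, and an
$n\times n$ matrix $X$ with $\|X\|<1$, define the reflection matrix
\[
 X^\sigma=\sigma_{22}+\sigma_{21}(1-X\sigma_{11})^{-1}X\sigma_{12}.
\]
It maps $a_2$ to $b_2$ when $b=\sigma a$ and $a_1=Xb_1$. Since
$|b_2|^2=|a_2|^2+|a_1|^2-|b_1|^2$, it is a contraction. For $|w|<1$ put
\[
 S_0=\sigma_0,\qquad S_j=(wS_{j-1})^{\sigma_j}\quad(1\le j<L).
\]

\begin{lem}\label{l:fac}
With the convention $(\sigma_L)_{11}=\sigma_L$,
\[
 \det(1-wU)=\prod_{j=1}^L\det\big(1-wS_{j-1}(\sigma_j)_{11}\big).
\]
\end{lem}
\begin{proof}
Let $w=z^2$. The matrix $J-z\Sigma$ is block tridiagonal, and its leading
$2n\times2n$ block
\[
 \begin{pmatrix}-zS_0&1\\1&-z(\sigma_1)_{11}\end{pmatrix}
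\]
has determinant $(-1)^n\det(1-wS_0(\sigma_1)_{11})$. The Schur complement
of this block is the corresponding matrix for the chain shortened by one
site, with $S_1$ in place of $S_0$. Iterate, and use (\ref{e:double}) and
$\det J=(-1)^N$.
\end{proof}

For an $m\times m$ matrix $X$ with $\|X\|<1$ let
\[
 C_m(X)=\E|\log\det(1-XV)|^2,
\]
where $V$ is Haar-distributed on $\mathrm U_m$ and
$\log\det(1-Y)=-\sum_{k\ge1}\Tr Y^k/k$. The logarithm of the $j$-th factor
in Lemma \ref{l:fac} has mean zero given $\sigma_0,\dots,\sigma_{j-1}$,
because $\sigma_j$ and $e^{i\theta}\sigma_j$ have the same law. These
logarithms are therefore orthogonal, and
\begin{equation}\label{e:var}
 \E|\log\det(1-wU)|^2
 =\sum_{j=1}^{L-1}\E C_{2n}(wS_{j-1}\oplus0)+\E C_n(wS_{L-1}).
\end{equation}

The right side depends only on the singular values of the $S_j$. These
form a Markov chain in a space of dimension $n$, and we must follow it for
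about $n$ steps. We encode a contraction $X$,
with $A=1-X^*X$, by the Gaussian integral of
\[
 \exp\big(-Z^*(1+\lambda A)Z-\tilde\zeta(1-\mu A)\zeta\big)
\]
over one commuting vector $Z$ and one anti-commuting vector $\zeta$. Up to
normalization this integral is
\begin{equation}\label{e:Psi}
 \Psi_X(\lambda,\mu)=\frac{\det(1-\mu A)}{\det(1+\lambda A)},
 \qquad(\lambda,\mu)\in D.
\end{equation}
It is an invariant of $X$ defined on a domain of fixed dimension, and
\[
 0\le\Psi_X\le1,\qquad\Psi_{X\oplus Y}=\Psi_X\Psi_Y,\qquad
 \Psi_1=1,\qquad\Psi_0=\Big(\frac{1-\mu}{1+\lambda}\Big)^m .
\]
We shall see that $C_m(X)$ is an integral of $\Psi_X$ over $D$, and that
$\E\Psi_{S_j}$ obeys a closed linear recursion.

\subsection{Notation}

We write $\la f,g\ra=\int_Dfg\,d\lambda\,d\mu$ and
\[
 f_X=\frac{\Psi_X}{\lambda+\mu},\qquad\text{so that}\qquad
 0\le f_X\le f_1=\frac1{\lambda+\mu}.
\]
We also use the coordinates $x=\lambda/(1+\lambda)\in[0,1)$ and
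$u=\mu/(1-\mu)\in[0,\infty)$, in which
\[
 d\lambda\,d\mu=\frac{dx\,du}{(1-x)^2(1+u)^2},\qquad
 \lambda+\mu=\frac{x+u}{(1-x)(1+u)},\qquad
 \Psi_0=\Big(\frac{1-x}{1+u}\Big)^m .
\]
Constants $C$, and those implied by $O(\cdot)$, do not depend on $n$ or
$L$.

\section{Bosonizing the Haar average}\label{s:bos}

\subsection{Hook invariants}

Let $\alpha=(a|b)$ run over the hook partitions $(a+1,1^b)$ with $a\ge0$
and $0\le b<m$. Write $|\alpha|=a+b+1$, and let $s_\alpha$ be the Schur
polynomial of an $m\times m$ matrix. We use the following classical
identities \cite{Mac}:
\begin{gather}
 \Tr Y^k=\sum_{|\alpha|=k}(-1)^bs_\alpha(Y),\qquad
 \frac{\det(1+uY)}{\det(1-xY)}=1+(x+u)\sum_\alpha x^au^bs_\alpha(Y),
 \label{e:hook}\\
 c_\alpha:=|\alpha|\,s_\alpha(1)=m\binom{m+a}a\binom{m-1}b .\notag
\end{gather}
For Haar-distributed $V$, Schur orthogonality gives
\begin{equation}\label{e:orth}
\begin{split}
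 \E s_\alpha(XV)\overline{s_{\alpha'}(XV)}
 &=\delta_{\alpha\alpha'}\,s_\alpha(X^*X)/s_\alpha(1),\\
 \E s_\alpha(XV^*YV)&=s_\alpha(X)s_\alpha(Y)/s_\alpha(1).
\end{split}
\end{equation}
The first identities in (\ref{e:hook}) and (\ref{e:orth}) yield
\begin{equation}\label{e:Cser}
 C_m(X)=\sum_\alpha\frac{s_\alpha(X^*X)}{|\alpha|\,c_\alpha}.
\end{equation}
For $\|X\|\le1$ each term lies in $[0,|\alpha|^{-2}]$, and there are at
most $m$ hooks of each size. Thus (\ref{e:Cser}) extends $C_m$
continuously to all contractions.

Since $\Psi_X=\Psi_0\det(1+uX^*X)/\det(1-xX^*X)$, the second identity in
(\ref{e:hook}) yields the expansion, with non-negative terms,
\begin{equation}\label{e:fser}
 f_X=f_0+\sum_\alpha s_\alpha(X^*X)\,\phi_\alpha,\qquad
 \phi_\alpha=x^au^b(1-x)^{m+1}(1+u)^{1-m}.
\end{equation}

\subsection{Integration formula}

\begin{lem}\label{l:euler}
One has $\la\phi_\alpha,1\ra=1/(mc_\alpha)$ and
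$\la\phi_\alpha,f_1\ra=1/(|\alpha|c_\alpha)$. The function $mf_0$ is a
probability density on $D$, under which $\lambda+\mu$ has mean at most
$2/(m-1)$.
\end{lem}
\begin{proof}
The first formula is a product of two Euler integrals:
\[
 \la\phi_\alpha,1\ra=\int_0^1x^a(1-x)^{m-1}dx
 \int_0^\infty\frac{u^b\,du}{(1+u)^{m+1}}=\frac1{mc_\alpha}.
\]
For the rest we use the identity, valid for $p,p'>0$,
\[
 \frac1{p+p'}\Big(\frac{(1-p)_+}{1+p'}\Big)^m
 =m\int_1^\infty(1-sp)_+^{m-1}(1+sp')^{-m-1}\,ds .
\]
Take $(p,p')=(x,u)$ and rescale $x$ and $u$ by $s$. This gives
\[
 \la\phi_\alpha,f_1\ra=\iint\frac{x^au^b\,\Psi_0}{x+u}\,dx\,du
 =m\,\la\phi_\alpha,1\ra\int_1^\infty s^{-a-b-2}ds
 =\frac1{|\alpha|c_\alpha}.
\]
Now take $(p,p')=(\mu,\lambda)$. This exhibits $mf_0$ as the mixture, with
weight $s^{-2}ds$, of the product of the probability densities
$ms(1-s\mu)_+^{m-1}$ and $ms(1+s\lambda)^{-m-1}$. Each of them has mean at
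most $1/(m-1)$.
\end{proof}

Comparing (\ref{e:Cser}) with (\ref{e:fser}), we obtain the bosonization
formula.

\begin{prop}\label{p:bos}
For every $m\times m$ contraction $X$,
\[
 C_m(X)=\int_D\big(\Psi_X-\Psi_0\big)\,
 \frac{d\lambda\,d\mu}{(\lambda+\mu)^2}.
\]
\end{prop}

\begin{rem}
The domain $D$ is the radial part of the product of the hyperbolic plane
and the sphere, and $d\lambda\,d\mu/(\lambda+\mu)^2$ is the radial part of
Efetov's measure \cite{Ef}. Neither depends on $m$. We may therefore use
the formula for $m=n$ and $m=2n$ at once, which is the point of the next
proof.
\end{rem}

\subsection{Passing through a block}

From now on $f_X$, $\phi_\alpha$ and $c_\alpha$ refer to $m=n$. On
non-negative functions define the symmetric operator
\[
 Tf=\sum_\alpha c_\alpha^2\,\la\phi_\alpha,f\ra\,\phi_\alpha .
\]

\begin{prop}\label{p:block}
Let $\|X\|<1$ and let $\sigma$ be Haar-distributed on $\mathrm U_{2n}$.
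Then
\begin{align}
 \E f_{X^\sigma}&=f_0+Tf_X,\label{e:rec}\\
 C_{2n}(X\oplus0)&=C_n(X)-\E C_n(X^\sigma)+C_{2n}(0\oplus1).\label{e:tel}
\end{align}
\end{prop}
\begin{proof}
For $\|Y\|<1$, a Schur complement gives
\[
 \det\big(1-(X\oplus Y)\sigma\big)=\det(1-X\sigma_{11})\det(1-YX^\sigma).
\]
The logarithms add, as one sees by scaling $X$ and $Y$ to zero. Replace
$\sigma$ by $(1\oplus V')\sigma(1\oplus V)$, with $V,V'$ independent and
Haar-distributed on $\mathrm U_n$. This preserves the law of $\sigma$,
leaves $\sigma_{11}$ unchanged, and replaces $X^\sigma$ by $V'X^\sigma V$.
Averaging over $V$ removes the cross term, so
\begin{equation}\label{e:two}
 C_{2n}(X\oplus Y)-C_{2n}(X\oplus0)=\E C_n(YV'X^\sigma).
\end{equation}
By (\ref{e:Cser}) and (\ref{e:orth}), the right side equals
\[
 \sum_\alpha c_\alpha^{-2}\,s_\alpha(Y^*Y)\;
 \E s_\alpha\big((X^\sigma)^*X^\sigma\big).
\]
By Prop.\ \ref{p:bos} and $\Psi_{X\oplus Y}=\Psi_X\Psi_Y$, the left side
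equals
\[
 \la f_X,f_Y-f_0\ra=\sum_\alpha s_\alpha(Y^*Y)\,\la\phi_\alpha,f_X\ra .
\]
The polynomials $s_\alpha$ are homogeneous and linearly independent. Hence
$\E s_\alpha((X^\sigma)^*X^\sigma)=c_\alpha^2\la\phi_\alpha,f_X\ra$, and
(\ref{e:fser}) gives (\ref{e:rec}).

By continuity, (\ref{e:two}) also holds for $Y=1$. Prop.\ \ref{p:bos} and
$\Psi_1=1$ give $C_{2n}(X\oplus1)=C_n(X)+C_{2n}(0\oplus1)$, and
(\ref{e:tel}) follows.
\end{proof}

\subsection{Multiplying by the spectral parameter}

For $0<q<1$ define, in the coordinates $x,u$,
\[
 (M_qf)(x,u)=q\Big(\frac{1-x}{1-qx}\Big)^{n+1}
 \Big(\frac{1+qu}{1+u}\Big)^{n-1}f(qx,qu).
\]
Then $M_qf_0=f_0$ and $M_q\phi_\alpha=q^{|\alpha|}\phi_\alpha$. By
(\ref{e:fser}),
\begin{equation}\label{e:abs}
 f_{wX}=M_qf_X\qquad\text{for }|w|^2=q .
\end{equation}
Put $\eps=1/q-1$. A change of variables shows that the transpose of $M_q$
is
\begin{equation}\label{e:Mt}
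\begin{gathered}
 (M_q^{\mathrm t}F)(\lambda,\mu)
 =(1+\eps)\frac{(1-\eps\lambda)_+^{n-1}}{(1+\eps\mu)^{n+1}}\,
 F(\hat\lambda,\hat\mu),\\
 \hat\lambda=\frac{(1+\eps)\lambda}{1-\eps\lambda},\qquad
 \hat\mu=\frac{(1+\eps)\mu}{1+\eps\mu},
\end{gathered}
\end{equation}
where the right side is understood to vanish for $\eps\lambda\ge1$. Define
\begin{equation}\label{e:gam}
 \gamma=\frac1\eps\int_q^1(M_r^{\mathrm t}1)\,\frac{dr}r
 =\frac1\eps\int_0^\eps
 \frac{(1-\eps'\lambda)_+^{n-1}}{(1+\eps'\mu)^{n+1}}\,d\eps' .
\end{equation}

\begin{lem}\label{l:inc}
If $S$ is a contraction and $|w|^2=q$, then
$C_n(S)-C_n(wS)=n\eps\la\gamma,f_S\ra+\log q$.
\end{lem}
\begin{proof}
By Lemma \ref{l:euler}, $n\la1,M_r\phi_\alpha\ra=r^{|\alpha|}/c_\alpha$
and $n\la1,M_rf_0\ra=1$. Therefore
\[
 n\eps\la\gamma,\phi_\alpha\ra=\frac{1-q^{|\alpha|}}{|\alpha|c_\alpha},
 \qquad n\eps\la\gamma,f_0\ra=-\log q .
\]
Now compare (\ref{e:Cser}) with (\ref{e:fser}).
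\end{proof}

We can now solve the model.

\begin{thm}\label{t:exact}
Let $\eta>0$, $q=e^{-\eta/N}$ and $P=M_q^{\mathrm t}T$. For all $n$ and
$L$,
\begin{equation}\label{e:exact}
 \Phi_N(\eta)=-\frac\eta n+n\eps\sum_{j=0}^{L-1}
 \Big(\la P^j\gamma,f_1\ra+(L-1-j)\,\la P^j\gamma,f_0\ra\Big).
\end{equation}
\end{thm}
\begin{proof}
Let $|w|^2=q$. By phase invariance, the left side of (\ref{e:var}) is
$\sum_kq^kk^{-2}\,\E|\Tr U^k|^2$. Insert (\ref{e:tel}) on the right. Since
$S_0$ is unitary, we get
\[
 \sum_{k\ge1}\frac{q^k}{k^2}\,\E|\Tr U^k|^2
 =C_n(1)+(L-1)C_{2n}(0\oplus1)
 -\sum_{j=0}^{L-1}\E\big(C_n(S_j)-C_n(wS_j)\big).
\]
The last sum tends to zero as $w\to1$, by uniform continuity of $C_n$.
Comparing with (\ref{e:PhiN}), we see that this sum is $\Phi_N(\eta)$. By
Lemma \ref{l:inc},
\[
 \Phi_N(\eta)=-\eta/n+n\eps\sum_{j=0}^{L-1}\la\gamma,\E f_{S_j}\ra .
\]
Finally $f_{S_0}=f_1$, so (\ref{e:rec}) and (\ref{e:abs}) give
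\begin{equation}\label{e:iter}
 \E f_{S_j}=(TM_q)^jf_1+\sum_{i=0}^{j-1}(TM_q)^if_0 .
\end{equation}
Transposition yields (\ref{e:exact}).
\end{proof}

\section{Separating the boson-boson and fermion-fermion sectors}
\label{s:sec}

\subsection{Two random walks}

Both $\phi_\alpha$ and $c_\alpha$ are products of a factor depending on
$a$ and a factor depending on $b$. Hence $T=T_B\otimes T_F$, where the
kernels of $T_B$ and $T_F$ with respect to $d\lambda'$ and $d\mu'$ are
\begin{gather*}
 n\sum_{a\ge0}\binom{n+a}a^2(xx')^a\big((1-x)(1-x')\big)^{n+1},\\
 n\sum_{b=0}^{n-1}\binom{n-1}b^2(uu')^b\big((1+u)(1+u')\big)^{1-n}.
\end{gather*}

\begin{lem}\label{l:walk}
$T_B$ and $T_F$ are the Markov operators of the jumps
\begin{align*}
 \lambda'&=\lambda+(1+2\lambda)\xi
   +2\sqrt{\lambda(1+\lambda)\xi(1+\xi)}\,\cos\theta,\\
 \mu'&=\mu+(1-2\mu)\zeta+2\sqrt{\mu(1-\mu)\zeta(1-\zeta)}\,\cos\theta .
\end{align*}
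In each line $\theta$ is an independent uniform angle, while $\xi\ge0$ and
$\zeta\in[0,1]$ have the densities $n(1+\xi)^{-n-1}$ and
$n(1-\zeta)^{n-1}$.
\end{lem}
\begin{proof}
By Parseval's identity, the two kernels are the averages over $\theta$ of
$n(1+\xi)^{-n-1}$ and $n(1-\zeta)^{n-1}$, where
\[
 1+\xi=\frac{|1-\sqrt{xx'}\,e^{i\theta}|^2}{(1-x)(1-x')},\qquad
 1-\zeta=\frac{|1+\sqrt{uu'}\,e^{i\theta}|^2}{(1+u)(1+u')}.
\]
The first expression is $\cosh^2(d/2)$, where $d$ is the hyperbolic
distance between the points with polar coordinates $(\lambda,0)$ and
$(\lambda',\theta)$. The second is $\cos^2(d/2)$ for the corresponding
points of the sphere. The measures $d\lambda'd\theta/2\pi$ and
$d\mu'd\theta/2\pi$ are invariant area elements. We may therefore pass to
polar coordinates about the starting point, and the laws of cosines give
the stated jumps.
\end{proof}

In the Appendix we show that $Y=\log((1+\lambda')/(1+\lambda))$ satisfies,
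uniformly in $\lambda$,
\begin{equation}\label{e:mom}
\begin{aligned}
 \E Y&=\frac1n, &
 \E Y^2&=\frac{2\lambda}{n(1+\lambda)}+O(n^{-2}),\\
 \E e^{-Y/2}&\le e^{-1/(5n)},\qquad &
 \E|Y|^3e^{|Y|/2}&=O(n^{-3/2})\quad(n\ge4).
\end{aligned}
\end{equation}

\subsection{Bounds in the non-compact sector}

By (\ref{e:Mt}) the operator $P$ also factors, $P=P_B\otimes P_F$, with
\[
 (P_BF)(\lambda)=\beta(\lambda)\,(T_BF)(\hat\lambda),\qquad
 \beta(\lambda)=(1-\eps\lambda)_+^{n-1},\qquad P_F1\le1+\eps .
\]
For $\kappa\ge0$ let $\psi_\kappa(\lambda)=(1+\kappa\lambda)^{-1/2}$. Since
$\int_0^1f_1\,d\mu=\log(1+1/\lambda)$, we have
\begin{equation}\label{e:log}
 \la\psi_\kappa,f_1\ra\le C\big(1+\log(1/\kappa)\big)
 \qquad(0<\kappa\le1).
\end{equation}

\begin{lem}\label{l:bound}
Let $n\ge2$ and $n\eps\le1$. For $0\le\kappa\le1$,
\begin{equation}\label{e:lyap}
 P_B\psi_\kappa\le\psi_{\min(1,\kappa+n\eps)},\qquad
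 P_B\psi_1\le e^{-1/(5n)}\psi_1 .
\end{equation}
Consequently, for all $j\ge0$,
\begin{equation}\label{e:b1}
 P^j\gamma\le2(1+\eps)^j\,\psi_{\min(1,(j+1)n\eps)}.
\end{equation}
If $\delta:=n^2\eps\le1/30$, then also
\begin{equation}\label{e:b2}
 P^j\gamma\le C\delta^{-1/2}\Big(1+\sqrt{\tfrac n{j+1}}\Big)
 e^{-j/(6n)}\,\psi_1 .
\end{equation}
\end{lem}
\begin{proof}
By (\ref{e:mom}), $T_B\psi_1\le e^{-1/(5n)}\psi_1$. The function
$\psi_\kappa=\psi_1/(\kappa+(1-\kappa)\psi_1^2)^{1/2}$ is a concave
non-decreasing function of $\psi_1$. Jensen's inequality therefore gives
$T_B\psi_\kappa\le\psi_\kappa$. Moreover $\hat\lambda\ge\lambda$,
$\beta\le e^{-n\eps\lambda/2}\le\psi_{n\eps}$ and
$\psi_{n\eps}\psi_\kappa\le\psi_{\kappa+n\eps}$. This proves
(\ref{e:lyap}).

From (\ref{e:gam}) we have
$\gamma\le\min(1,1/(n\eps\lambda))\le2\psi_{n\eps}$, and (\ref{e:b1})
follows by induction. For $j<n$, (\ref{e:b2}) follows from (\ref{e:b1})
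and $\psi_\kappa\le\kappa^{-1/2}\psi_1$. Each further step multiplies the
bound by at most $(1+\eps)e^{-1/(5n)}\le e^{-1/(6n)}$.
\end{proof}

\section{The full chain in the limit}\label{s:lim}

In Sects.\ \ref{s:crit} and \ref{s:loc}, $\eta>0$ is fixed and
$n,L\to\infty$. Note that $\eps\ge\eta/N$ and $N\eps=\eta+O(1/N)$.

\subsection{The critical window}\label{s:crit}

\begin{prop}\label{p:crit}
If $L/n\to t<\infty$, then $\Phi_N(\eta)\to\Phi_t(\eta)$.
\end{prop}
\begin{proof}
Consider the Markov chain $(\lambda^{(i)},\mu^{(i)})$ on $D$ whose step
consists of the map $(\lambda,\mu)\mapsto(\hat\lambda,\hat\mu)$ followed by
the two independent jumps of Lemma \ref{l:walk}. Stop it if
$\eps\lambda\ge1$. Let $\pi_\eps(\lambda,\mu)$ be the prefactor in
(\ref{e:Mt}). Then
\[
 (P^j\gamma)(\lambda,\mu)=\mathbb E_{\lambda,\mu}\Big[
 \gamma(\lambda^{(j)},\mu^{(j)})
 \prod_{i<j}\pi_\eps(\lambda^{(i)},\mu^{(i)})\Big].
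\]

The following estimates hold locally uniformly on $D$. The deterministic
map moves a point by $O(\eps)$, and $L\eps\to0$. The jump of $\lambda$ has
mean $(1+2\lambda)/n+O(n^{-2})$, second moment
$2\lambda(1+\lambda)/n+O(n^{-2})$ and fourth moment $O(n^{-2})$. The same
holds for $\mu$, with $1-2\mu$ and $2\mu(1-\mu)$. Thus $L$ times the mean
and the covariance of a step converge to the drift and the diffusion
matrix of (\ref{e:gen}), and $L$ times the fourth moment tends to zero.

The limiting martingale problem is well posed by the Yamada--Watanabe
theorem, and it does not explode because its coefficients grow linearly.
Under these conditions the diffusion approximation theorem
\cite[Ch.~7, Sect.~4]{EK} applies: whenever the starting points converge,
the chain at time $\lfloor sL\rfloor$ converges in law, as a process in
$s\in[0,1]$, to $(\lambda_s,\mu_s)$.

Locally uniformly we have $\gamma\to1$ and
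$L\log\pi_\eps\to-\eta(\lambda+\mu)$. The expression under the expectation
is at most $(1+\eps)^L\to1$. Hence
\begin{equation}\label{e:conv}
 (P^{\lfloor sL\rfloor}\gamma)(\lambda_n,\mu_n)\to v_s(\lambda,\mu)
 \qquad\text{whenever }(\lambda_n,\mu_n)\to(\lambda,\mu).
\end{equation}

Now rewrite (\ref{e:exact}), with $j=\lfloor sL\rfloor$, as
\[
 \Phi_N(\eta)=-\frac\eta n+N\eps\int_0^1\Big(\la P^j\gamma,f_1\ra
 +\frac{L-1-j}n\,\la P^j\gamma,nf_0\ra\Big)ds .
\]
By (\ref{e:b1}), $P^j\gamma\le C\psi_{\min(1,\eta s)}$. By (\ref{e:log}),
this bound is integrable against $f_1\,d\lambda\,d\mu\,ds$. By Lemma
\ref{l:euler}, the probability densities $nf_0$ concentrate at the origin.
Dominated convergence and (\ref{e:conv}) give (\ref{e:Phit}).
\end{proof}

\subsection{The localized regime}\label{s:loc}

Here we compare the walk with an explicit test function. Let
\[
 \chi(z)=\int_0^\infty e^{-y-z/y}\,dy=2\sqrt z\,K_1(2\sqrt z),\qquad
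 F_0(z)=\frac{1-\chi(z)}z,
\]
and put $\vartheta=z\,d/dz$ and $\varrho(z)=\min(z,1/z)^{1/2}$. Bessel's
equation reads $z\chi''=\chi$, which is equivalent to
\begin{equation}\label{e:ode}
 (\vartheta^2+\vartheta)F_0=-\chi .
\end{equation}
The standard expansions of $K_1$ show that $\chi$ and its derivatives
decay faster than any power at infinity, and that
$F_0(z)=-\log z+c_0+O(z\log z)$ at zero for a constant $c_0$. The latter
expansion may be differentiated termwise. In particular
\begin{equation}\label{e:F0}
\begin{gathered}
 0\le F_0\le Cz^{-1/2},\qquad
 |\vartheta F_0|+|\vartheta\chi|\le C\min(1,1/z),\\
 |\vartheta^2F_0|+|\vartheta^3F_0|+z\chi\le C\varrho .
\end{gathered}
\end{equation}

\begin{lem}\label{l:test}
Let $n\ge4$ and $\delta=n^2\eps\le1/30$. Put $z=\delta(1+\lambda)$ and
$F(\lambda)=F_0(z)$. Then
\[
 |\gamma-n(F-PF)|\le CR,\qquad
 R:=n^{-1/2}\varrho(z)+\delta^{1/2}\psi_1(\lambda).
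\]
\end{lem}
\begin{proof}
We note that $\delta z^{-1/2}=\delta^{1/2}\psi_1$, so $\delta F=O(R)$.

First we remove $\mu$. The factors in $\gamma$ and $PF$ that depend on
$\mu$ are $1+O(n\eps)$. Let
\[
 \gamma_B=\gamma|_{\mu=0}=\frac{1-(1-\eps\lambda)_+^n}{n\eps\lambda}.
\]
We have $n\eps\gamma_B\le2(n\eps)^{1/2}\psi_1=O(R)$, and
$\delta P_BF=O(R)$ by (\ref{e:lyap}). Hence $\gamma=\gamma_B+O(R)$ and
$nPF=nP_BF+O(R)$.

Next we expand the jump. Since $F(\lambda')=F_0(ze^Y)$ and
$\varrho(ze^y)\le e^{|y|/2}\varrho(z)$, Taylor's formula with
(\ref{e:mom}), (\ref{e:ode}) and (\ref{e:F0}) gives
\[
 n(T_BF-F)=\vartheta F_0+\frac\lambda{1+\lambda}\,\vartheta^2F_0
 +O(n^{-1/2}\varrho)=-\chi+O(R).
\]

The map $\lambda\mapsto\hat\lambda$ replaces $z$ by
$\hat z=z/(1-\eps\lambda)$. Using $n\eps\lambda\le z/n$ we find
\[
 \beta\log(\hat z/z)\le\eps\lambda(1-\eps\lambda)_+^{n-2}
 \le Cn^{-1}(n\eps\lambda)^{1/2}\le Cn^{-3/2}z^{1/2}.
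\]
By (\ref{e:F0}), both $n\beta|F_0(\hat z)-F_0(z)|$ and
$\beta|\chi(\hat z)-\chi(z)|$ are therefore $O(R)$. Also
$\beta R(\hat\lambda)\le R(\lambda)$. Altogether,
\[
 n(F-PF)=n(1-\beta)F+\beta\chi+O(R).
\]

Finally, the formula for $\gamma_B$ gives
$n(1-\beta)=\delta\lambda(\gamma_B-\beta/n)$, and
$\delta\lambda F=1-\chi-\delta F$. Hence
\[
 \gamma_B-n(1-\beta)F-\beta\chi
 =(\gamma_B-\beta)\chi+\frac\beta n(1-\chi)
 +\Big(\gamma_B-\frac\beta n\Big)\delta F .
\]
The first term is $O(R)$ because $0\le\gamma_B-\beta\le z/n$. The second
is $O(R)$ because $\beta\le\min(1,(n/z)^{1/2})$ and
$1-\chi\le C\min(1,z^{1/2})$. The third is $O(\delta F)=O(R)$.
\end{proof}

\begin{prop}\label{p:loc}
If $L/n\to\infty$, then
\[
 \Phi_N(\eta)=-\eta\log\eta+\eta\big(\log(L/n)+c_0\big)+o(1).
\]
\end{prop}
\begin{proof}
Now $\delta=n^2\eps\sim\eta n/L\to0$. Let $g=\sum_{j\ge0}(TM_q)^jf_0$.
Formula (\ref{e:iter}) holds for a chain of any length, and $f_S\le f_1$
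for every contraction $S$. Therefore
\[
 0\le g\le f_1,\qquad g=f_0+TM_qg .
\]
By (\ref{e:exact}), the quantity $(\Phi_N(\eta)+\eta/n)/(N\eps)$ differs
from $\la\gamma,g\ra$ by at most
\[
 \frac1L\sum_{j\ge0}\Big(\la P^j\gamma,f_1\ra
 +(j+1)\la P^j\gamma,f_0\ra\Big).
\]
By (\ref{e:b2}) and $\la1,f_0\ra=1/n$, this is
$O(\delta^{-1/2}n/L)=O(\delta^{1/2})$.

The function $F$ of Lemma \ref{l:test} has $\la F,f_1\ra<\infty$, so the
equation for $g$ gives $\la F-PF,g\ra=\la F,f_0\ra$. Thus
\[
 \la\gamma,g\ra=\la F,nf_0\ra+O(\la R,f_1\ra).
\]
Here $\la R,f_1\ra=O(n^{-1/2}+\delta^{1/2})$, since
$\int_0^\infty\varrho(z)\,dz/z<\infty$. Lemma \ref{l:euler} and the
boundedness of $\vartheta F_0$ give
\[
 \la F,nf_0\ra=F_0(\delta)+O(1/n)=-\log\delta+c_0+o(1).
\]
The claim follows because $N\eps=\eta+O(1/N)$ and $\log\delta=O(\log N)$.
\end{proof}

\subsection{Behaviour at large frequency}

\begin{lem}\label{l:AS}
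For $0\le t<\infty$ one has $\Phi_t(\eta)/\sqrt\eta\to\sqrt t$ as
$\eta\to\infty$.
\end{lem}
\begin{proof}
For $t=0$ we have $v_s=e^{-\eta s(\lambda+\mu)}$, and so
\begin{equation}\label{e:t0}
 \Phi_0(\eta)=\int_D\frac{1-e^{-\eta(\lambda+\mu)}}{(\lambda+\mu)^2}\,
 d\lambda\,d\mu=O(\log\eta).
\end{equation}

Let $t>0$, write $v_s=v_s^B(\lambda)\,v_s^F(\mu)$, and put
$s=\tau/\sqrt\eta$. When started at zero, each of $\sqrt\eta\,\lambda_s$
and $\sqrt\eta\,\mu_s$ converges in law, as a process in $\tau$, to the
diffusion with generator $t\,\partial_yy\,\partial_y$. For that diffusion
the Feynman--Kac equation with potential $y$ and initial value $1$ has the
solution
\[
 \exp\big(-y\tanh(\sqrt t\,\tau)/\sqrt t\big)\big/\cosh(\sqrt t\,\tau).
\]
Hence $v_s^B(0)$ and $v_s^F(0)$ both tend to $1/\cosh(\sqrt t\,\tau)$.

The function $v_s^B$ is non-increasing in $\lambda$, by the comparison
theorem for one-dimensional diffusions. The Markov property then gives
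$v^B_{s+s'}(\lambda)\le v^B_s(\lambda)\,v^B_{s'}(0)$. In particular
$v_s^B(0)\le Ce^{-c\tau}$ for some $c>0$ and all large $\eta$. Passing to
the limit in (\ref{e:lyap}), as in the proof of Prop.\ \ref{p:crit}, gives
$v_s^B\le\psi_{\min(1,\eta s)}$. Splitting $s$ in half, we obtain for large
$\eta$ and $s\le1$
\[
 v_s\le Ce^{-c\tau/2}\,\psi_{\min(1,\tau/2)} .
\]
For fixed $\tau>0$ and $\lambda>0$ we have $v_s(\lambda,\mu)\to0$.
Dominated convergence in (\ref{e:Phit}) therefore yields
\[
 \frac{\Phi_t(\eta)}{\sqrt\eta}\longrightarrow
 t\int_0^\infty\frac{d\tau}{\cosh^2(\sqrt t\,\tau)}=\sqrt t .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

By Props.\ \ref{p:crit} and \ref{p:loc} there are constants $a_N$ such
that $\Phi_N(\eta)-a_N\eta\to\Phi_t(\eta)$ for every $\eta>0$. Hence the
second differences of $\Phi_N$ converge. By (\ref{e:PhiN}), $-\Phi_N''$ is
positive and decreasing on $(0,\infty)$, and
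$|\Phi_N''(\eta)|\le|\Phi_N''(\operatorname{Re}\eta)|$. The functions
$\Phi_N''$ are therefore locally bounded in the right half-plane,
uniformly in $N$. Any locally uniform subsequential limit agrees with
$\Phi_t''$ on the positive axis, as one sees by integrating twice.
Montel's theorem proves the first assertion.

By (\ref{e:poi}), the Poisson integrals of $\rho_N$ converge to the
non-negative harmonic function
$1-2\operatorname{Re}\Phi_t''(2\pi(y+i\omega))$. This function is bounded
as $y\to\infty$. By the Herglotz representation it is the Poisson integral
of its boundary measure (\ref{e:rhot}), and $\rho_N$ converges vaguely to
that measure. In particular $\rho_t$ determines $\Phi_t''$.

From (\ref{e:t0}) we get $-\Phi_0''=(1-e^{-\eta})/\eta^2$, while
$-\Phi_\infty''=1/\eta$. These give the stated formulas for $\rho_0$ and
$\rho_\infty$. The asymptotics of $\Phi_t$ is Lemma \ref{l:AS}. If
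$\rho_t=\rho_{t'}$, then $\Phi_t-\Phi_{t'}$ is affine, and Lemma
\ref{l:AS} together with $\Phi_\infty=-\eta\log\eta$ forces $t=t'$.
Continuity in $t$ follows by a diagonal argument, because the convergence
holds along every sequence with $n,L\to\infty$ and $L/n\to t$. \qed

\subsection{Proof of Corollary \ref{c:herm}}

Let $c(A)=(A-i)(A+i)^{-1}$ be the Cayley transform. It carries the Cauchy
ensemble to Haar measure \cite{Br}. We may thus take $\Sigma=c(h)$ with
$h=h_0\oplus\dots\oplus h_L$. For real $E$ put $V(E)=\Sigma\,c(J-E)$. Then
\[
 1-V(E)=2i\,(h+i)^{-1}(\mathcal H-E)(J-E+i)^{-1}.
\]
So $E$ is an eigenvalue of $\mathcal H$ exactly when $1$ is an eigenvalue
of $V(E)$, and the multiplicities agree.

Since $J^2=1$, we have $V(0)=-i\Sigma J$, which has the same law as
$\Sigma J$. By (\ref{e:double}), the eigenphases of $V(0)$ near zero are
therefore distributed as the numbers $\theta_k/2$ near zero. Moreover
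\[
 V(E)^{-1}V'(E)=-\frac{2i}{1+(J-E)^2}=-i+O(E)
\]
in operator norm. Every eigenphase of $V(E)$ thus moves with velocity
$-1+O(E)$. It follows that the eigenvalues of $\mathcal H$ near zero are in
bijection with the small eigenphases $\phi$ of $V(0)$, and that
$E=\phi+O(\phi^2)$.

On compact sets, the points $NE_k/\pi$ are therefore within $O(1/N)$ of
the points of a copy of $\mathcal P$. By (\ref{e:rho}) and Theorem
\ref{t:main}, the number of points of $\mathcal P$ in a compact set has
bounded second moment. Uniform continuity of $\varphi$ now gives the
claim. \qed

\section{Appendix: moments of the jump}

We prove (\ref{e:mom}). Put $y=\xi/(1+\xi)$, which has the density
$n(1-y)^{n-1}$ on $[0,1]$. Lemma \ref{l:walk} can be written as
\[
 Y=\log(1+\xi)+\log|1+re^{i\theta}|^2,\qquad
 r^2=\frac{\lambda y}{1+\lambda}\le y .
\]
The first summand is exponentially distributed with mean $1/n$. The second
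has $\theta$-average zero and mean square
$2\sum_{k\ge1}r^{2k}/k^2=2r^2+O(r^4)$. Since $\E y=1/(n+1)$ and
$\E y^2=O(n^{-2})$, the formulas for $\E Y$ and $\E Y^2$ follow.

From $r^2\le y$ we get $e^{|Y|/2}\le\sqrt{1+\xi}+\sqrt\xi$, and hence
$|Y|\le2\sqrt\xi$. For $n\ge4$ this gives
\[
 \E|Y|^3e^{|Y|/2}\le16\,\E\xi^{3/2}(1+\xi)^{1/2}=O(n^{-3/2}).
\]

Finally, by Parseval's identity,
\[
 \int_0^{2\pi}\frac{d\theta}{2\pi\,|1+re^{i\theta}|}
 =\sum_{k\ge0}\Big(\frac{(1/2)_k}{k!}\Big)^2r^{2k}
 \le\sum_{k\ge0}\frac{(1/4)_k}{k!}\,r^{2k}=(1-r^2)^{-1/4}.
\]
The inequality holds term by term, because
$(k+\tfrac12)^2\le(k+\tfrac14)(k+1)$. Since $(1+\xi)^{-1}=1-y$, we conclude
that
\[
 \E e^{-Y/2}\le\E(1-y)^{1/4}=\frac n{n+1/4}\le e^{-1/(5n)} .
\]

\end{document}
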